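\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\MP}{\mathcal P}
\newcommand{\MC}{\mathcal C}
\newcommand{\MN}{\mathcal N}
\newcommand{\MT}{\mathcal T}
\newcommand{\MW}{\mathcal W}
\newcommand{\BV}{\mathbf V}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{Equations in mapping class groups and finite rigid subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be an orientable surface of finite type. We prove that there is an algorithm deciding whether a finite system of equations and inequations has a solution in the mapping class group of $S$. In particular, the Diophantine problem is decidable in every braid group. The same method decides which finite subgraphs of a pants graph or of a curve graph are rigid.
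\end{abstract}

\section{Introduction}

Write $S=S_{g,n}$ for the orientable surface with genus $g$ and $n$ punctures, and $\Mod^\pm(S)$ for its extended mapping class group. Aramayona and Leininger~\cite{AL} found finite subgraphs of the curve graph $\MC(S)$ whose only embeddings in $\MC(S)$ come from mapping classes. For the pants graph $\MP(S)$, following work of Margalit~\cite{Mar}, Aramayona~\cite{Ara} and Maungchang~\cite{Mau}, Hern\'andez Hern\'andez, Leininger and Maungchang~\cite{HLM} constructed a finite subgraph whose embeddings in any pants graph all come from embeddings of surfaces. An embedding of a finite graph in one of these graphs is a solution of finitely many equations and inequations in a mapping class group. The homomorphisms classified by Aramayona and Souto~\cite{AS} and De Pool~\cite{DP} are also solutions of finite systems. Each of these theorems solves a specially chosen system, which raises the question of what can be done with an arbitrary one.

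Makanin~\cite{Mak} gave an algorithm for arbitrary systems in a free group. Algorithms are also known for hyperbolic groups (Rips and Sela~\cite{RS}, Dahmani and Guirardel~\cite{DG}), toral relatively hyperbolic groups (Dahmani~\cite{Dah}) and right-angled Artin groups (Diekert and Muscholl~\cite{DM}). Liang~\cite{Lia} solved equations in central extensions of hyperbolic groups, such as the braid group $B_3$. For larger mapping class groups, particular problems have been solved, including conjugacy (Hemion~\cite{Hem}; see also Tao~\cite{Tao}) and the recognition of finite induced subgraphs of $\MC(S)$ (Aougab, Biringer and Gaster~\cite{ABG}). As far as we know, the general problem was open whenever $3g-3+n>1$. We solve it for all surfaces.

\begin{theorem}[\textbf{Main theorem}]\label{T:main}
Let $A$ be a finite index subgroup of $\Mod^\pm(S_{g,n})$, or the mapping class group, relative to the boundary, of an orientable finite type surface with boundary. There is an algorithm which decides whether a finite system of equations and inequations over $A$ has a solution in $A$.
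\end{theorem}

Here an \textbf{equation} or \textbf{inequation} over $A$ is a condition $w=1$ or $w\neq1$, where $w$ is a word in the unknowns, their inverses and elements of $A$. Thus the existential theory of $A$, with constants, is decidable. The algorithm depends on $A$, and we give no bound on its running time.

As in~\cite{HLM}, let $Q\subset S'$ be a multicurve, and let $f$ be a homeomorphism from $S$ to a component of $S'-Q$, all other components being pairs of pants. These define a map $f^Q\colon\MP(S)\to\MP(S')$ by $f^Q(u)=f(u)\cup Q$. Call $X\subset\MP(S)$ \textbf{rigid for $S'$} if every injective simplicial map $X\to\MP(S')$ is the restriction of some $f^Q$. Call $X\subset\MC(S)$ \textbf{rigid} if every injective simplicial map $X\to\MC(S)$ is the restriction of an element of $\Mod^\pm(S)$.

\begin{theorem}\label{T:rigid}
Let $S$ and $S'$ be surfaces of positive complexity. There is an algorithm which decides whether a finite subgraph of $\MP(S)$ is rigid for $S'$, and one which decides whether a finite subgraph of $\MC(S)$ is rigid.
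\end{theorem}

The main theorem also has the following consequences. The last was known for three strands and for exponent sum two, by work of Orevkov~\cite{Ore1,Ore2}.

\begin{corollary}\label{C:applications}
For each group $A$ as above, and each $n$, there are algorithms which
\begin{enumerate}
\item decide whether a finitely presented group has a homomorphism to $A$ that is injective on a given finite list of words;
\item compute commutator length in $[A,A]$;
\item decide whether a braid in $B_n$ is quasipositive.
\end{enumerate}
\end{corollary}

The proof shortens a solution, first in $\MC(S)$ and then in the curve graphs of smaller and smaller subsurfaces. In each curve graph we follow the strategy of~\cite{RS,Dah,DG}, which lifts equations to a virtually free group by means of canonical paths. Our paths combine the cylinders and counting functions of~\cite{RS}, an averaging argument of Mineyev~\cite{Min}, and Bowditch's finiteness theorem for tight geodesics~\cite{Bow}. Stable cylinders for curve graphs were constructed differently by Petyt, Spriano and Zalloum~\cite{PSZ}. To separate different subsurfaces we adapt the ping-pong argument of Clay, Leininger and Mangahas~\cite{CLM}. Reduced words in subsurface groups also underlie the model theory of the curve graph developed by Disarlo, Koberda and de la Nuez Gonz\'alez~\cite{DKN}.

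\bigskip
\noindent
\textbf{Outline of the paper.} Section~\ref{sec:background} fixes notation and states the results we quote. We construct canonical paths in Section~\ref{sec:paths}, and use them in Section~\ref{sec:one} to shorten solutions in a single subsurface. The induction proving the main theorem is in Section~\ref{sec:general}. Section~\ref{sec:subgraphs} treats finite subgraphs.

\section{Background and definitions}\label{sec:background}

General references are~\cite{FM,MM1,MM2}. Fix $S=S_{g,n}$ with \textbf{complexity} $\kappa(S)=3g-3+n\geq1$. Put $G=\Mod^\pm(S)$, and fix a finite index normal subgroup $\Gamma<G$ consisting of orientation preserving classes. Elements of $G$ are given as words in a finite generating set. A \textbf{constant}, including one implied by $O(\cdot)$, depends only on $S$, $\Gamma$ and choices fixed once and for all. The algorithm stores finitely many constants and group elements. Only the bounds that depend on its input have to be computed.

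A \textbf{domain} is the isotopy class of a connected essential subsurface $W$ which either is an annulus about a curve or has $\kappa(W)\geq1$. Its \textbf{level} is $0$ in the first case and $\kappa(W)$ in the second. For an annulus, $\partial W$ means the core curve. Distinct domains are \textbf{disjoint} if they have disjoint representatives. Distinct domains of the same level are disjoint or else \textbf{overlap}, meaning that the boundary of each cuts the other. Let $N_W$ be the stabilizer of $W$ in $G$, and let $\Gamma_W\lhd N_W$ consist of the elements of $\Gamma$ supported in $W$. In particular $\Gamma_S=\Gamma$. Fix a finite set $\MW$ containing exactly one domain from each $G$-orbit.

A \textbf{block} is a possibly empty set $\BV$ of pairwise disjoint domains which contains the annulus about each boundary curve of each of its members. Put $\Gamma_\BV=\prod_{V\in\BV}\Gamma_V$. A domain $W$ is \textbf{nested} in $\BV$ if it is contained in a member of $\BV$, in which case $\Gamma_W<\Gamma_\BV$. Fix a finite set of \textbf{standard} blocks which meets every $G$-orbit and includes, for each $W\in\MW$, the smallest block containing $W$. Other blocks are given as translates of standard ones.

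Let $\pi_W$ be subsurface projection to $\MC(W)$, and let $d_W(\cdot,\cdot)$ be the diameter of the union of two projections. Fix a complete marking $\mu$ of $S$.

\begin{lemma}\label{L:projections}
There is a constant $C\geq1$ with the following properties.
\begin{enumerate}
\item For every domain $W$, we have $d_W(\mu,g\mu)\leq C$ if $g$ is trivial or a generator, and $d_W(\mu,\partial U)\leq C$ if $U\in\MW$ and $\partial U$ cuts $W$.
\item If $U$ and $W$ overlap and $\nu$ is a marking, then $\min\{d_U(\partial W,\nu),d_W(\partial U,\nu)\}\leq C$.
\item If $U$ and $W$ are disjoint and have the same level, then every element of $\Gamma_U$ commutes with $\Gamma_W$ and moves each vertex of $\MC(W)$ by at most $C$.
\item If $\BV$ is standard, $h\in\Gamma_\BV$, and $W$ is not nested in $\BV$, then $d_W(\mu,h\mu)\leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two fixed markings or multicurves have bounded distance in all domains that both cut~\cite{MM2}, which gives (1). Part (2) is Behrstock's inequality~\cite{Beh}. In (4), if a boundary curve $\gamma$ of a member of $\BV$ cuts $W$, then
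\[
d_W(\mu,h\mu)\leq d_W(\mu,\gamma)+d_{h^{-1}W}(\gamma,\mu)=O(1).
\]
Otherwise, as in (3), the domain $W$ lies outside the support of the mapping class, and is nonperipheral there if it is an annulus. If $W$ is not an annulus, the action on $\MC(W)$ is trivial. If it is, the action preserves orientation and fixes an arc crossing the annular cover, so it moves every vertex a bounded distance.
\end{proof}

Suppose that $W$ is not an annulus. Then $\MC(W)$ is hyperbolic~\cite{MM1}. We write $(x|y)_p$ for the Gromov product. Choose an integer $\delta\geq1$ so that points of geodesics $[p,x]$ and $[p,y]$ at the same distance $s\leq(x|y)_p$ from $p$ are within $\delta$ of each other. We use \textbf{tight geodesics} in the sense of~\cite{Bow}; in the Farey graph all geodesics count as tight. Any two vertices are joined by one. Tightness is preserved by mapping classes, reversal and passing to subpaths.

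\begin{theorem}[{Bowditch~\cite[Theorem 1.2]{Bow}}]\label{T:Bowditch}
There is a constant $\beta\geq2$ with the following property. If $a,b,c\in\MC(W)$ and $d(c,\{a,b\})\geq\beta$, then at most $\beta$ vertices within $10\delta$ of $c$ lie on tight geodesics that start within $10\delta$ of $a$ and end within $10\delta$ of $b$.
\end{theorem}

For the Farey graph this is elementary. Such a vertex lies on a fixed geodesic $[a,b]$, or on a circuit of bounded length through a nearby edge of $[a,b]$. Each edge lies in boundedly many circuits of a given length.

\begin{theorem}[{Behrstock, Kleiner, Minsky and Mosher~\cite[Proposition 5.2]{BKMM}}]\label{T:gate}
Let $\eta_0,\eta_1,\ldots,\eta_r$ be markings of $W$. There is a marking $\eta$ of $W$ such that, for every domain $U$ of $W$, the set $\pi_U(\eta)$ is at bounded distance from a point of the convex hull of $\pi_U(\eta_1)\cup\cdots\cup\pi_U(\eta_r)$ nearest to $\pi_U(\eta_0)$. The bound depends only on $W$ and $r$.
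\end{theorem}

A subset of a group is \textbf{rational} if it consists of the products read along the accepted paths of a finite automaton whose edges are labeled by group elements.

\begin{theorem}[{Dahmani and Guirardel~\cite{DG}}]\label{T:DG}
There is an algorithm which, given a presentation of a virtually free group, a finite system of equations with constants, and rational subsets in which the unknowns must lie, decides whether there is a solution.
\end{theorem}

\section{Canonical paths in a curve graph}\label{sec:paths}

Fix a nonannular $W\in\MW$. Put $\MC=\MC(W)$ and choose $o\in\pi_W(\mu)$. Let $H$ be the image of $N_W$ in $\Mod^\pm(W)$, where boundary components are treated as punctures. Both $H$ and the image of $\Gamma_W$ have finite index. Our aim is to choose paths whose triangles are tripods, apart from a short central loop. We first construct weights along geodesics that depend very little on distant endpoints.

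\begin{lemma}\label{L:weights}
There are constants $\ell$ and $\theta\in(0,1)$, and an $H$-equivariant family of functions $\omega_{xy}=\omega_{yx}$ from the vertices of $\MC$ to $[0,1]$, with the following properties.
\begin{enumerate}
\item If $d(p,\{x,y\})<2\ell$, then $\omega_{xy}(p)=0$. At all other vertices of a tight geodesic from $x$ to $y$, the value is $1$.
\item The support of $\omega_{xy}$ lies within $6\delta$ of any geodesic $[x,y]$, and meets each sphere about $x$ in $O(1)$ vertices.
\item $|\omega_{xy}(p)-\omega_{xz}(p)|=O(\theta^{(y|z)_p})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\ell=\beta+10\delta$, with $\beta$ an integer. Fix $p$, and let $\Sigma_j$ be the sphere of radius $j\ell$ about $p$. For a vertex $b$ with $j=\lfloor d(p,b)/\ell\rfloor\geq2$, let $\sigma(b)$ be the set of vertices of $\Sigma_{j-1}$ on tight geodesics from $p$ to vertices within $3\delta$ of $b$. This set is nonempty and lies within $\delta$ of the vertex $[p,b]\cap\Sigma_{j-1}$. By Theorem~\ref{T:Bowditch} it has at most $\beta$ elements.

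Starting at a vertex $x$ with $d(p,x)\geq2\ell$, move repeatedly from the current vertex $b$ to a uniformly random element of $\sigma(b)$. Let $\nu_p(x)$ be the distribution on arrival in $\Sigma_1$. Fix any geodesic $[p,x]$ and put $x_j=[p,x]\cap\Sigma_j$. The walk meets $\Sigma_j$ within $\delta$ of $x_j$. Indeed, this holds at the first step. If $d(b,x_j)\leq\delta$ and $d(b',b)\leq3\delta$, then $(b'|x_j)_p\geq j\ell-4\delta\geq(j-1)\ell$, so it holds at the next step too.

Compare the walks from $y$ and $z$. For $2\leq j\leq(y|z)_p/\ell-1$, their positions $b,b'\in\Sigma_j$ are within $3\delta$. A tight geodesic $[p,b]$ therefore contributes a vertex to both $\sigma(b)$ and $\sigma(b')$. We can couple the walks to meet with probability at least $1/\beta$ at each such step, and to agree once they have met. Thus
\begin{equation}\label{E:coupling}
\|\nu_p(y)-\nu_p(z)\|_1=O(\theta^{(y|z)_p}),\qquad \theta=(1-1/\beta)^{1/\ell}.
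\end{equation}

If $d(p,\{x,y\})\geq2\ell$, choose $a$ and $b$ independently according to $\nu_p(x)$ and $\nu_p(y)$. Let $\omega_{xy}(p)$ be the probability that $p$ lies on a tight geodesic starting within $\delta$ of $a$ and ending within $\delta$ of $b$. Otherwise put $\omega_{xy}(p)=0$. Part (1) follows because subpaths of tight geodesics are tight. Part (3) is trivial if $(y|z)_p<2\ell$, and otherwise follows from~\eqref{E:coupling}.

Suppose $\omega_{xy}(p)>0$. Then $p$ lies on a tight geodesic with endpoints within $2\delta$ of $x_1$ and $y_1$. Hence $(x_1|y_1)_p\leq4\delta$, which forces $(x|y)_p<5\delta$. So $p$ is within $6\delta$ of a vertex $c\in[x,y]$. The endpoints of the tight geodesic are then within $10\delta$ of the two vertices of $[x,y]$ at distance $\ell$ from $c$. By Theorem~\ref{T:Bowditch}, each $c$ accounts for at most $\beta$ vertices $p$. This proves (2).
\end{proof}

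For constants $D,D'$ to be chosen, a \textbf{node} is a finite subset of $\MC$ with diameter between $3$ and $D$. Let $\MN$ be the graph of nodes, two distinct nodes being adjacent if their union has diameter at most $D'$. A node fills $W$, so its stabilizer in $H$ is finite. Fix a node $*$ containing $o$. For large $D'$, the graph $\MN$ is connected and every node is within distance one of the orbit $H*$. We view a path in $\MN$ as a path in $\MC$ by choosing a vertex in each node; the word \textbf{quasigeodesic} always refers to distances in $\MC$. Paths may pause at a node.

\begin{lemma}\label{L:paths}
For suitable $D,D'$, there are uniformly quasigeodesic paths $P_t(g,h)$ in $\MN$ from $g*$ to $h*$, defined for $g,h\in H$ and $t\in(0,1)$, such that:
\begin{enumerate}
\item $P_t(ag,ah)=aP_t(g,h)$, and $P_t(h,g)$ is the reverse of $P_t(g,h)$;
\item given $r\geq1$ triples $(g,h,k)$, there is a single $t$ for which each loop $P_t(g,h)P_t(h,k)P_t(k,g)$ is freely homotopic in $\MN$ to a loop of length $O(r)$.
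\end{enumerate}
\end{lemma}
\begin{proof}
Put $x=go$ and $y=ho$. If $d(x,y)<5\ell$, go from $g*$ to $h*$ in one step. Otherwise define the \textbf{cylinder} $Y_{xy}=\{p:\omega_{xy}(p)>t\}$. For $p,q\in Y_{xy}$, write $q\prec p$ if $d(p,q)\geq100\delta$ and $d(x,q)<d(x,p)$. Define a \textbf{height} by
\[
\tau_{xy}(p)=\#\{q\in Y_{xy}:q\prec p\}-\#\{q\in Y_{xy}:p\prec q\}.
\]
Since the cylinder is within $6\delta$ of $[x,y]$, exchanging $x$ and $y$ reverses $\prec$. Thus $\tau_{yx}=-\tau_{xy}$. If $d(x,p)\leq d(x,p')$, then Lemma~\ref{L:weights}(2) gives
\begin{equation}\label{E:height}
\tau_{xy}(p')-\tau_{xy}(p)=2\,\#\{q\in Y_{xy}:d(x,p)<d(x,q)\leq d(x,p')\}+O(1).
\end{equation}
By Lemma~\ref{L:weights}(1) and (2), this is comparable to $d(x,p')-d(x,p)$, up to additive and multiplicative constants.

For each integer $j$ from $\min\tau_{xy}$ to $\max\tau_{xy}$, let $A_j=\{p\in Y_{xy}:|\tau_{xy}(p)-j|\leq M\}$. If the constant $M$ is large, then $A_j$ contains four consecutive vertices of a tight geodesic. Its diameter is bounded, so it is a node for suitable $D$. Let $P_t(g,h)$ start at $g*$, pass through the $A_j$ in order, and end at $h*$. For suitable $D'$ this is a path in $\MN$. It is a uniform quasigeodesic by~\eqref{E:height}, and (1) holds by construction.

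For (2), put $z=ko$. Since $(y|z)_p\geq(y|z)_x-d(x,p)$, Lemma~\ref{L:weights} gives
\[
\sum_{d(x,p)\leq(y|z)_x-s}|\omega_{xy}(p)-\omega_{xz}(p)|=O(\theta^s).
\]
The left side bounds the measure of the set of $t$ for which $Y_{xy}$ and $Y_{xz}$ differ in the ball of radius $R=(y|z)_x-s$ about $x$. We can therefore choose $s=O(r)$ and $t$ so that the cylinders agree in these balls at all $3r$ corners.

At such a corner, $\tau_{xy}-\tau_{xz}$ has the constant value $|Y_{xz}|-|Y_{xy}|$ within distance $R-100\delta$ of $x$. By~\eqref{E:height}, the paths $P_t(g,h)$ and $P_t(g,k)$ have identical nodes until they reach distance $R-O(1)$ from $x$. This assertion is empty if either path is a single step. Finally, $(y|z)_x+(x|z)_y=d(x,y)$. Cancelling the common initial paths at the three corners thus leaves $O(s+1)$ steps on each side.
\end{proof}

\section{A single subsurface}\label{sec:one}

Fix $W\in\MW$, and write $|x|=d_W(\mu,x\mu)$ for $x\in N_W$. We show that finitely many elements can be shortened while keeping their multiplication table.

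\begin{definition}
An \textbf{$L$-copy} of a finite set $E\subset N_W$ is a map $x\mapsto x'$ from $E$ to $N_W$ such that:
\begin{enumerate}
\item $x'\in\Gamma_Wx$;
\item $x'y'=z'$ whenever $x,y,z\in E$ and $xy=z$;
\item $x'=x$ if $|x|\leq L$, and $|x'|>L$ otherwise.
\end{enumerate}
\end{definition}

An $L$-copy restricts to an $L_0$-copy of any subset, for every $L_0\leq L$.

\begin{theorem}\label{T:copy}
There is a computable function $R(n,L)$ such that every set of at most $n$ elements of $N_W$ has an $L$-copy with $|x'|\leq R(n,L)$ for all $x$.
\end{theorem}

There are usually infinitely many $x$ with $|x|\leq L$. It is essential for the induction that $R$ does not depend on which of them lie in $E$.

We need one preliminary lemma for nonannular $W$. Let $J$ be the kernel of $N_W\to H$. Its elements have representatives that are the identity on $W$, so $J$ commutes with $\Gamma_W$. The group $Z=J\cap\Gamma_W$ consists of multitwists about $\partial W$, and is free abelian of finite rank.

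\begin{lemma}\label{L:splice}
For each $K$ there is $c$ with the following property. Let $F<H$ be finite. Suppose that $u,p,q,v$ lie in this order on a $K$-quasigeodesic in $\MC$, and that each has an $F$-orbit of diameter at most $D$. Then there is $z\in\Gamma_W$, commuting with the preimage of $F$ in $N_W$, such that
\[
d(p,zq)\leq c\qquad\text{and}\qquad (u|zv)_p\leq c.
\]
\end{lemma}
\begin{proof}
There are finitely many conjugacy classes of finite subgroups of $H$, so we may fix $F$. It acts on $\Gamma_W$ by conjugation. Let $A$ be the fixed subgroup. The image of $A$ has finite index in the centralizer $C_H(F)$. Indeed, if the image of $z\in\Gamma_W$ centralizes $F$, then $f\mapsto z^{-1}\,{}^f\!z$ is a cocycle with values in $Z$, depending additively on $z$. When its class in the finite group $H^1(F;Z)$ vanishes, $zZ$ meets $A$.

We claim that the vertices whose $F$-orbits have diameter at most $D$ lie at bounded distance from $Ao$. Given such a vertex, choose a marking $\eta_1$ of $W$ containing it. Apply Theorem~\ref{T:gate} to a fixed marking $\eta_0$ and the orbit $F\eta_1$. The resulting marking $\eta$ projects close to the given vertex. The family of convex hulls is $F$-invariant, and $F\eta_0$ is bounded. Hence $d_U(\eta,f\eta)=O(1)$ for all $U$ and all $f\in F$. By the distance formula~\cite{MM2}, $F$ moves $\eta$ a bounded distance in the marking graph.

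The action of $H$ on that graph is proper and cocompact. Write $\eta=g\eta'$, with $\eta'$ in a fixed finite set. There are then finitely many possible homomorphisms $f\mapsto g^{-1}fg$, so $g$ lies in one of finitely many cosets $C_H(F)g_i$. The claim follows.

By~\cite{Iva}, the image of $A$ is finite or reducible, is virtually generated by a pseudo-Anosov class $\zeta$, or contains independent pseudo-Anosov classes. In the first case $Ao$ is bounded and we take $z=1$. In the second, the four points lie near a quasi-axis of $\zeta$, in order up to bounded error. We take a lift of a power of $\zeta$ that moves $q$ close to $p$.

In the third case choose $a_1,a_2,a_3\in A$ and $c_0$ so that $(a_io|a_jo)_o$ and $(a_i^{-1}o|a_j^{-1}o)_o$ are at most $c_0$ for $i\neq j$, while each $d(o,a_io)$ is much larger than $c_0+\delta$. By the claim there are $z_1,z_2\in A$ with $z_1p$ and $z_2q$ close to $o$. Hyperbolicity shows that $(z_1u|a_io)_o>c_0+\delta$ for at most one $i$, and that $(z_2v|a_i^{-1}o)_o>c_0+\delta$ for at most one $i$. For a remaining index, $(a_io|a_iz_2v)_o$ is large, and so $(z_1u|a_iz_2v)_o\leq c_0+2\delta$. Take $z=z_1^{-1}a_iz_2$.
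\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:copy}]
First let $W$ be an annulus. Then $\Gamma_W=\langle T\rangle$ acts coboundedly on the quasi-line $\MC(W)$. Write each $x\in E$ as $T^{a_x}k_x$ with $|k_x|=O(1)$. A relation $xy=z$ becomes $a_x\pm a_y-a_z=e$ with $e=O(1)$. Compute $L_1$ so that $|a|>L_1$ implies $|T^ak_x|>L$. We look for integers $a_x'$ satisfying the same linear equations, with $a_x'=a_x$ if $|a_x|\leq L_1$, and $|a_x'|>L_1$ otherwise. This solvable problem belongs to a finite list computable from $n$ and $L$. Presburger arithmetic decides which problems on the list are solvable. Finding one solution of each gives a computable bound, and we put $x'=T^{a_x'}k_x$.

Now suppose that $W$ is not an annulus.

\medskip
\noindent\textbf{Step 1: lifting to a tree.}
Let $\widetilde H$ be the group of pairs $(g,[\gamma])$, where $g\in H$ and $[\gamma]$ is a homotopy class of paths in $\MN$ from $*$ to $g*$. The product is $(g,[\gamma])(h,[\eta])=(gh,[\gamma\cdot g\eta])$. This group acts on the universal cover $\MT$ of $\MN$, whose base vertex we also call $*$. Vertex stabilizers inject into $H$ and are finite, so their orders are bounded by a constant $f$. For $\lambda\in\widetilde H$, write $I(\lambda)=[*,\lambda*]\subset\MT$.

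Apply Lemma~\ref{L:paths} to the images in $H$ of the triples $(1,x,z)$, one for each relation $xy=z$ in $E$. For $x\in E$ with image $\bar x$, put $\tilde x=(\bar x,[P_t(1,\bar x)])$. Every node is within distance one of $H*$, so the $j$th relation lifts to
\begin{equation}\label{E:lift}
\tilde x\,\tilde y\,\tilde z^{-1}=u_jc_ju_j^{-1}.
\end{equation}
Here $u_j,c_j\in\widetilde H$, the image of $c_j$ in $H$ is trivial, and $I(c_j)$ has length $O(n^2)$. Each $I(\tilde x)$ projects to a uniform quasigeodesic, since removing backtracking only shortens the parameter intervals between the remaining nodes.

\medskip
\noindent\textbf{Step 2: finitely many trees.}
Let $\Lambda$ be generated by the $\tilde x$, $u_j$ and $c_j$; there are at most $r=n+2n^2$ of them. Let $\MT_\Lambda$ be the convex hull of $\Lambda*$. The action on $\MT_\Lambda$ is cocompact with finite stabilizers. So this tree is locally finite and $\Lambda$ is virtually free. Call a vertex \textbf{essential} if it has degree at least three or lies in $\Lambda*$. These vertices cut the tree into arcs. We call the two halves of each arc \textbf{branches}. No element inverts a branch, and every branch has length at least $1/2$.

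There are $O(r)$ orbits of branches. To see this, take a free subgroup of some finite index $m$. It acts freely and has rank at most $mr$, so its quotient graph satisfies $\sum_v(\deg v-2)\leq2mr$. At most $m$ vertices come from $\Lambda*$, and all others have degree at least two. The degrees of the essential vertices therefore sum to $O(mr)$. Each $\Lambda$-orbit of branches contributes at least $m/f$ to this sum, which proves the assertion.

Regard the branches as edges, forgetting their lengths. The based $\Lambda$-tree is then the Bass--Serre tree of a graph of finite groups from a finite list computable from $n$.

\medskip
\noindent\textbf{Step 3: the kernel $J$.}
Let $\widehat\Lambda<\Lambda\times N_W$ consist of pairs with the same image in $H$. It is an extension of $\Lambda$ by $J$. Let $\rho\colon\widehat\Lambda\to N_W$ be the second projection. We construct $\Delta\lhd\widehat\Lambda$ such that
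\[
\Delta\cap J=1,\qquad\rho(\Delta)\subset\Gamma_W,
\]
and such that its image $\bar\Delta$ in $\Lambda$ has index bounded by a computable function of $n$.

By Step 2, there is a free normal subgroup $\Lambda_0<\Lambda$, of computably bounded index $m$, whose image in $H$ lies in that of $\Gamma_W$. The normal subgroup $\Theta=\widehat\Lambda\cap(\Lambda_0\times\Gamma_W)$ is a central extension of $\Lambda_0$ by $Z$. Since $\Lambda_0$ is free, there is a retraction $\Theta\to Z$. The conjugation action of $\widehat\Lambda$ on $\operatorname{Hom}(\Theta,Z)$ is trivial on $\Theta J$, so it factors through $\Lambda/\Lambda_0$. Summing the $m$ translates of the retraction gives an equivariant homomorphism $\Theta\to Z$ which is multiplication by $m$ on $Z$. Let $\Delta$ be its kernel. Then $\Delta\cap J=\Delta\cap Z=1$, and $\Lambda_0/\bar\Delta$ embeds in $Z/mZ$, as required.

\medskip
\noindent\textbf{Step 4: bounding the number of branches.}
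Fix a constant $k$. Call $\lambda\in\Lambda$ \textbf{admissible} if $I(\lambda)$ has at least $k$ branches, and every segment of $k$ consecutive branches in it is a $\Lambda$-translate of a segment of some $I(\tilde x)$. For large $k$, the local-to-global property of quasigeodesics in $\MC$ gives a constant $K$ such that all admissible $I(\lambda)$, and all $I(\tilde x)$, project to $K$-quasigeodesics.

The admissible elements form a rational set. As states, take representatives $\sigma$ of the allowed orbits of oriented segments with $k$ branches. Join $\sigma$ to $\sigma'$ by an edge labeled $\lambda$ whenever $\lambda\sigma'$ is obtained by advancing $\sigma$ by one branch. Add an initial edge to $\sigma$ labeled $\lambda$ whenever $\lambda\sigma$ starts at $*$, and a final edge from $\sigma$ labeled $\lambda$ whenever $\sigma$ ends at $\lambda*$. This automaton is finite. A counter allows us to impose a lower bound on the number of branches.

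Compute $L_1\geq k$ from $n$ and $L$ with the following two properties. First, the $I(c_j)$, and the $I(\tilde x)$ with $|x|\leq L$, have length at most $L_1/2$. Second, $|g|>L$ whenever $(\lambda,g)\in\widehat\Lambda$ and $\lambda$ is admissible with more than $L_1$ branches. Consider unknowns $\lambda_x,v_j\in\Lambda$ subject to the following requirements:
\begin{enumerate}
\item[(a)] $\lambda_x\lambda_y\lambda_z^{-1}=v_jc_jv_j^{-1}$ for each equation~\eqref{E:lift};
\item[(b)] $\lambda_x\in\bar\Delta\tilde x$ and $v_j\in\bar\Delta u_j$;
\item[(c)] $\lambda_x=\tilde x$ if $I(\tilde x)$ has at most $L_1$ branches, and otherwise $\lambda_x$ is admissible with more than $L_1$ branches.
\end{enumerate}
This system has the solution $\lambda_x=\tilde x$, $v_j=u_j$. Up to isomorphism, it belongs to a finite list computable from $n$ and $L$. Indeed, it is specified by a graph of groups from Step 2, a pattern of relations, cosets of a subgroup of bounded index, a set of orbits of segments with $k$ branches, and elements with boundedly many branches.

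Use Theorem~\ref{T:DG} to find the solvable systems on the list, and search for one solution of each. It follows that our system has a solution in which every $I(\lambda_x)$ has at most $L_2$ branches, where $L_2$ is computable from $n$ and $L$.

Let $X_x$ be the unique lift of $\lambda_x$ in the coset $\Delta\cdot(\tilde x,x)$. Choose a lift of $u_j$ to $\widehat\Lambda$, and let $V_j$ be the lift of $v_j$ in the same coset of $\Delta$. Then
\begin{equation}\label{E:relations}
X_xX_yX_z^{-1}=V_j\,(c_j,1)\,V_j^{-1},
\end{equation}
because this holds modulo $J$ and modulo $\Delta$. Thus $x\mapsto\rho(X_x)$ is an $L$-copy of $E$. It remains to control the lengths of the branches.

\medskip
\noindent\textbf{Step 5: shortening long branches.}
Let $L_3\geq L_1$ be an integer, to be chosen. Call a branch \textbf{long} if its length exceeds $2L_3+2$ and it lies in a translate of some $I(\lambda_x)$. From each orbit of long branches choose one, $e$, and orient it. Let $u,v\in\MC$ be the projections of its first and last vertices in $\MT$. Let $p$ be the projection of the vertex $L_3$ steps after the first, and $q$ that of the vertex $L_3$ steps before the last.

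The finite group $\Stab_\Lambda(e)$ preserves every node along $e$. Lemma~\ref{L:splice} gives $z_e\in\Gamma_W$, commuting with $\rho(\Stab_{\widehat\Lambda}(e))$, such that $d(p,z_eq)\leq c$ and $(u|z_ev)_p\leq c$. Set $z_{Xe}=\rho(X)z_e\rho(X)^{-1}$ for $X\in\widehat\Lambda$, which is well defined. Assign the inverse element to the reverse of a branch. If $X$ has image $\lambda\in\Lambda$, and $I(\lambda)$ crosses the oriented long branches $e_1,\ldots,e_s$ in that order, define
\[
\rho'(X)=z_{e_1}\cdots z_{e_s}\,\rho(X).
\]
Since the assignment $e\mapsto z_e$ is equivariant and backtracking cancels, $\rho'$ is a homomorphism. Put $x'=\rho'(X_x)\in\Gamma_Wx$. The paths $I(c_j)$ contain no long branch, so $\rho'(c_j,1)=1$. By~\eqref{E:relations}, all relations $xy=z$ are preserved. Likewise $x'=x$ if $|x|\leq L$.

We now estimate $|x'|$. Follow the projection of $I(\lambda_x)$, but omit the middle of each long branch, from $p$ to $q$ or from $q$ to $p$. Translate the piece following the $i$th omission by $z_{e_1}\cdots z_{e_i}$. This gives a chain of $K$-quasigeodesics from near $o$ to near $x'o$, with gaps of size $O(1)$. Hence $|x'|=O(L_2L_3+1)$.

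If nothing was omitted, then $x'=\rho(X_x)$, which has size greater than $L$ whenever $x$ does. Otherwise every piece has at least $L_3$ steps. Consider a junction, translated to the chosen branch $e$ and read in its direction. Let $a$ and $z_eb$ be the far endpoints of the two adjacent pieces. Stability of quasigeodesics shows that $(a|u)_p$ and $(z_eb|z_ev)_p$ are at least $L_3/K-O(1)$. As $(u|z_ev)_p\leq c$, we get $(a|z_eb)_p=O(1)$ once $L_3$ exceeds a constant.

Thus the pieces are long and the Gromov products at all junctions are bounded. Hyperbolicity gives $|x'|\geq L_3/K-O(1)$. A computable choice of $L_3$ makes this greater than $L$, and the proof is complete.
\end{proof}

\section{General systems}\label{sec:general}

For the induction, and for use in Section~\ref{sec:subgraphs}, we enlarge the class of problems. A \textbf{system} has finitely many unknowns, each ranging over $\Gamma_W$ for a specified $W\in\MW$, and finitely many \textbf{conditions}
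\[
w\in\Gamma_\BV\Gamma_{\BV'}\qquad\text{or}\qquad w\notin\Gamma_\BV\Gamma_{\BV'}.
\]
Here $\BV,\BV'$ are blocks and $w$ is a word in the unknowns, their inverses and elements of $G$. Empty blocks give equations and inequations. The \textbf{level} of an unknown is that of its domain.

\begin{theorem}[Main Theorem for systems]\label{T:systems}
There is an algorithm which decides whether a system has a solution.
\end{theorem}

Fix a level $k$, and define
\[
\|g\|=\sup\{d_W(\mu,g\mu):W\text{ has level }k\}.
\]
This is subadditive and invariant under inversion. By Lemma~\ref{L:projections}(1), it is computably bounded in terms of word length. Let $U\in\MW$ and $x\in\Gamma_U$. Lemma~\ref{L:projections}(4) gives
\begin{equation}\label{E:norm}
\|x\|\leq C\quad\text{if $U$ has level less than $k$},\qquad
\|x\|\leq\max\{C,|x|\}\quad\text{if $U$ has level $k$},
\end{equation}
where $|x|=d_U(\mu,x\mu)$. Call a block $\BV$ \textbf{$B$-bounded} if $d_W(\mu,h\mu)\leq B$ for every $h\in\Gamma_\BV$ and every $W$ of level $k$ not nested in $\BV$. The translate of a standard block by $c$ is $(C+2\|c\|)$-bounded.

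\begin{lemma}\label{L:words}
Given $m$ and $B$, one can compute $n$ and $L$ with the following property. Let $\BV,\BV'$ be $B$-bounded, and let
\[
w=c_0x_1c_1\cdots x_mc_m,
\]
where $\|c_i\|\leq B$, $x_i\in\Gamma_{W_i}$, and each $W_i\in\MW$ has level $k$. Then there are sets $E_W\subset N_W$, each of size at most $n$ and with $x_i\in E_{W_i}$, such that for any $L$-copies of these sets,
\[
w\in\Gamma_\BV\Gamma_{\BV'}\iff w'=c_0x_1'c_1\cdots x_m'c_m\in\Gamma_\BV\Gamma_{\BV'}.
\]
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Put
\[
g_i=c_0\cdots c_{i-1},\quad g=g_{m+1},\quad U_i=g_iW_i,\quad y_i=g_ix_ig_i^{-1},\quad M=(m+2)(B+C).
\]
Then $w=y_1\cdots y_mg$ and $y_i\in\Gamma_{U_i}$. The elements $g_i$ and the domains $U_i$ are the same for $w'$. We have $\|g_i\|\leq(m+1)B$, and so $d_{U_i}(\mu,\partial U_j)\leq M$ whenever $U_i$ and $U_j$ overlap. We take $L\geq10M$, and also at least as large as the value for $m-1$ and $2B+10M$. There are four cases.

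\medskip
\noindent\textbf{Case 1: some $|x_i|\leq10M$.} Every $L$-copy fixes $x_i$. Treat $c_{i-1}x_ic_i$ as a single coefficient. Its norm is at most $2B+10M$ by~\eqref{E:norm}, so the induction hypothesis applies.

\medskip
\noindent\textbf{Case 2: $U_i=U_j$ for some $i<j$, and all intervening domains are disjoint from $U_i$.} Then $W_i=W_j$, and $h=g_i^{-1}g_j\in N_{W_i}$ satisfies $|h|\leq2M$. The element $y_j$ commutes with the intervening factors. So $w$ is unchanged if we delete $x_j$ and replace $x_i$ by $x=x_ihx_jh^{-1}$. Apply the induction hypothesis to this shorter word. Add to $E_{W_i}$ the elements $x_i,x_j,h^{\pm1}$ and the partial products of $x$. Every $L$-copy then has $x'=x_i'hx_j'h^{-1}$, so the same rewriting applies to $w'$.

\medskip
\noindent\textbf{Case 3: a factor can be absorbed at one end.} By this we mean that some $U_i$ is nested in $\BV$ and disjoint from all earlier domains, or that some $U_i$ is nested in $g\BV'$ and disjoint from all later ones. Deleting $x_i$ multiplies $w$ on the left by an element of $\Gamma_\BV$, or on the right by an element of $\Gamma_{\BV'}$. The same is true for $w'$. Apply the induction hypothesis to the shorter word.

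\medskip
In these three cases we add at most eight elements, including the deleted letters, to the sets given by induction. Hence $n$ is computable.

\medskip
\noindent\textbf{Case 4: none of the above.} Let the sets $E_W$ consist of the letters $x_i$. For any $L$-copies, $w'$ is also in this case. It therefore suffices to show that $w\notin\Gamma_\BV\Gamma_{\BV'}$. Note that
\[
d_{U_i}(\mu,y_i\mu)\geq|x_i|-2\|g_i\|>8M.
\]
Suppose that $w=hh'$, with $h\in\Gamma_\BV$ and $h'\in\Gamma_{\BV'}$. Put $\nu_i=(y_1\cdots y_{i-1})^{-1}h\mu$ for $1\leq i\leq m+1$. Since Case 3 fails, $U_1$ is not nested in $\BV$, and so $d_{U_1}(\mu,\nu_1)\leq B$. Let $i\leq m$ be the last index with $d_{U_i}(\mu,\nu_i)\leq M$. Let $j>i$ be the first index for which $U_j$ is not disjoint from $U_i$, or $j=m+1$ if there is none. Lemma~\ref{L:projections}(3) gives
\begin{equation}\label{E:large}
d_{U_i}(\mu,\nu_j)\geq d_{U_i}(y_i\mu,\nu_i)-mC>6M.
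\end{equation}

If $j\leq m$, then $U_j$ overlaps $U_i$, because Case 2 fails. Thus $d_{U_i}(\partial U_j,\nu_j)>5M$, and Behrstock's inequality gives $d_{U_j}(\partial U_i,\nu_j)\leq C$. Hence
\[
d_{U_j}(\mu,\nu_j)\leq\|g_i\|+2C\leq M,
\]
contrary to the choice of $i$. If $j=m+1$, then $g^{-1}U_i$ is not nested in $\BV'$, because Case 3 fails. As $\nu_{m+1}=g(h')^{-1}\mu$, we obtain $d_{U_i}(\mu,\nu_{m+1})\leq\|g\|+B\leq M$, contrary to~\eqref{E:large}.
\end{proof}

\begin{lemma}\label{L:descend}
Let $W\in\MW$. Given $R$, one can compute finitely many subsets of $\Gamma_W$ of the form
\[
c_0\Gamma_{U_1}c_1\cdots\Gamma_{U_r}c_r,
\]
with $c_i\in G$ and each $U_i\in\MW$ of lower level than $W$, whose union contains $\{x\in\Gamma_W:|x|\leq R\}$.
\end{lemma}
\begin{proof}
If $W$ is an annulus, list sufficiently many powers of a generator, taking $r=0$. Otherwise choose a finite subgraph $Y\subset\MC(W)$ containing $o$ and an edge from every $\Gamma_W$-orbit. The set
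\[
\Omega=\{a\in\Gamma_W:aY\cap Y\neq\emptyset\}
\]
is a finite union of cosets of vertex stabilizers. Covering a geodesic $[o,xo]$ by translates of $Y$ shows that $|x|\leq R$ implies $x\in\Omega^{R+1}$.

The stabilizer in $\Gamma_W$ of a curve $\gamma$ contains, with finite index, the product of the groups $\Gamma_U$, where $U$ runs over the components of $W-\gamma$ other than pants and the annuli about $\gamma$ and $\partial W$. All these domains have lower level. Each such $\Gamma_U$ is conjugate to the group of a member of $\MW$. So $\Omega$ is a fixed finite union of sets of the required form, and we expand $\Omega^{R+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:systems}]
Let $k$ be the largest level of an unknown, and suppose that there is a solution. Substitute it into the words of the system. Regard the values of lower level unknowns as part of the coefficients. By~\eqref{E:norm}, each word satisfies the hypotheses of Lemma~\ref{L:words}, with $m$ and $B$ computable from the system alone.

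For each $W\in\MW$ of level $k$, take the union of the resulting sets $E_W$. Add the identity, the values of the unknowns with domain $W$, and their inverses. Apply Theorem~\ref{T:copy}, using the largest $L$ that occurs. The copies respect inverses and take elements of $\Gamma_W$ into $\Gamma_W$. Replace the values of the level $k$ unknowns by their copies, and keep all other values. By Lemma~\ref{L:words} this is again a solution.

We have thus computed $R$ such that the system, if solvable, has a solution with $|x|\leq R$ for every unknown of level $k$. Substitute for each such unknown one of the expressions from Lemma~\ref{L:descend}, with new unknowns of lower level. Doing this in all possible ways gives finitely many systems with no unknown of level $k$ or higher. The original system is solvable if and only if one of these is.

After at most $\kappa(S)+1$ rounds, no unknowns remain. If all blocks are empty, the solution of the word problem in $G$ finishes the algorithm. In general we must still decide whether a given element lies in $\Gamma_\BV\Gamma_{\BV'}$. This is one equation, with an unknown for each member of the two blocks, so it is decided by the case just proved.
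\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $A$ has finite index in $G$, choose $\Gamma<A$. Replace each unknown by $cx$, where $x$ ranges over $\Gamma_S=\Gamma$ and $c$ runs through coset representatives of $\Gamma$ in $A$. Now apply Theorem~\ref{T:systems}. The closed torus has the same extended mapping class group as $S_{1,1}$, and the remaining surfaces with $\kappa\leq0$ have finite groups.

Let $W$ be a surface with boundary and $\kappa(W)\geq1$. Attach a twice-punctured disk to each boundary component to obtain $S$, and let $\Gamma$ be the orientation preserving subgroup of $G$. The mapping class group of $W$ is then isomorphic to $\Gamma_W$ by~\cite[Theorem 3.18]{FM}, and Theorem~\ref{T:systems} applies. If $\kappa(W)\leq0$, the group is finitely generated free abelian, and the problem lies in Presburger arithmetic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:applications}]
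For (1), the images of the generators are the unknowns, the relators give equations, and injectivity on the list gives inequations. For (2), test the equation $a=[x_1,y_1]\cdots[x_r,y_r]$ for $r=0,1,2,\ldots$. For (3), recall that a braid is quasipositive if it is a product of conjugates of $\sigma_1$. The number of factors must equal its exponent sum, so this is a single equation in the mapping class group of the punctured disk.
\end{proof}

\section{Finite subgraphs}\label{sec:subgraphs}

In this section $G$ is the extended mapping class group of the target surface, and $\mathcal G$ is its pants graph or curve graph. There are finitely many $G$-orbits of vertices and of oriented edges, and we fix representatives.

Let $v_1,\ldots,v_j$ be vertices. Their common stabilizer contains $\Gamma_\BV$ with finite index, for a block $\BV$ that can be read off from the curves. If $j=0$, the block is the whole surface. For pants decompositions, it consists of the annuli about their common curves. For curves, it consists of the annuli about the boundary of the subsurface they fill, together with the complementary components of positive complexity.

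We can compute coset representatives for $\Gamma_\BV$ in this stabilizer. For one vertex, conjugate a stored list belonging to its orbit representative. For several vertices, membership in the common stabilizer is then a Boolean combination of conditions. Theorem~\ref{T:systems} decides whether the cosets found so far exhaust it, and if they do not we search for another.

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
Let $X$ have vertices $u_1,\ldots,u_s$. Write a map $\phi\colon X\to\mathcal G$ as $\phi(u_i)=a_ir_i$, where $a_i\in G$ is unknown and $r_i$ is one of finitely many representatives. Write the image of each edge in the same way. An equality $ar=br$ says that $b^{-1}a\in\Stab(r)$, which is a finite disjunction of conditions. Thus the statement that $\phi$ is injective and simplicial is a finite disjunction of systems. Unknowns in $G$ are reduced to unknowns in $\Gamma$ as before.

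The maps permitted by the definition of rigidity form finitely many $G$-orbits. For curve graphs there is one orbit. For pants graphs there are finitely many orbits of multicurves $Q$, and the stabilizer of $Q$ and of a complementary component induces a finite index subgroup of the extended mapping class group of that component.

It remains to express that $\phi$ is not in the orbit of a given map $\psi$. Put $v_i=\psi(u_i)$. One possibility is that some $\phi(u_i)$ is not in the orbit of $v_i$, and this is determined by the choice of $r_i$. Otherwise, consider the longest initial part of the tuple that can be matched. We see that $\phi\notin G\psi$ exactly when there are $0\leq j<s$ and $a,b\in G$ with
\[
\phi(u_i)=av_i\ \ (i\leq j),\qquad \phi(u_{j+1})=bv_{j+1},\qquad
a^{-1}b\notin\Stab(v_1,\ldots,v_j)\,\Stab(v_{j+1}).
\]
The product of stabilizers is a computable finite union of sets $c\,\Gamma_\BV\Gamma_{\BV'}c'$, so the last requirement is a finite conjunction of conditions. Hence $X$ fails to be rigid if and only if one of finitely many computable systems is solvable. Theorem~\ref{T:systems} decides this.
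\end{proof}

\end{document}
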